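# Likelihood theory for Cox, cluster and determinantal point processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stationary point process is observed once, in a growing window. We prove that its exact likelihood is locally asymptotically normal at almost every parameter, assuming only that the observed process mixes rapidly and that the moments of its score have the natural order. Nothing is assumed about the conditional law of latent variables given the data, and "almost every" cannot be removed in this generality. The theorem covers Poisson cluster, log-Gaussian Cox and determinantal processes. For the last two classes we show that there are no exceptional parameters. We deduce efficiency of maximum likelihood, a Bernstein–von Mises theorem, and optimal one-sample and two-sample tests with χ² limits.

## 1. Introduction

### Previous results

Heinrich [8] sought tests, with known limit laws, of two hypotheses: that a point pattern has a given non-Poisson law, and that two independent patterns have the same law. He obtained such tests by rescaling Ripley's K-function. By his Lemma 2, however, the rescaled statistic is asymptotically a function of the number of points. Against contiguous alternatives it therefore detects only changes of intensity. Functional limit theorems for the unscaled K-function were proved later [3, 23]. Their limits depend on the model, and the resulting tests carry no optimality guarantee.

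For independent data from a parametric model, the likelihood ratio solves both problems optimally. This rests on local asymptotic normality (LAN). The corresponding spatial theory is known for Poisson processes [12] and for weakly interacting Gibbs processes [11, 18].

For spatial Cox, cluster and determinantal processes, the existing limit theorems concern substitutes for the likelihood, such as composite likelihood, Palm likelihood and minimum contrast [2, 7, 22]. To my knowledge, neither LAN nor asymptotic normality of the maximum likelihood estimator was known for the standard spatial models in these three classes. There are two obstacles.

* For Cox and cluster processes, the likelihood is an integral over a latent field. Related results use independent observations [15], forgetting of the filter in dimension one [1], or correlation-decay assumptions on a hidden Markov field [13]. The result of Comets and Gidas [5] needs no such assumption but gives only consistency.
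* For determinantal processes, maximum likelihood is in routine use [14], but it involves the log-determinant of a random, nearly singular matrix. Poinas and Lavancier [21] explain this difficulty and prove their likelihood approximation only on $\mathbb Z^d$.

### Setting

Let $\Theta\subset\mathbb R^k$ be open, and let $P_\theta$, $\theta\in\Theta$, be laws of a point process $X$ on $\mathbb R^d$ that are invariant under $\mathbb Z^d$. Let $\mathcal F_A$ be generated by $X\cap A$. Theorems 1 and 2 use only these σ-fields, so they also hold for random fields.

A *cell* is a set $z+[0,1)^d$ with $z\in\mathbb Z^d$, and $Q_n=[0,n)^d$. Write $\alpha_\theta(A,B)$ for the strong mixing coefficient between $\mathcal F_A$ and $\mathcal F_B$. **All bounds, in hypotheses and in proofs, are uniform for $\theta$ in compact subsets of $\Theta$.** We make two assumptions.

**(M)** For every $q$ and all finite unions of cells $A,B$ at distance at least 1,
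$$\alpha_\theta(A,B)\le C_q|A||B|\operatorname{dist}(A,B)^{-q}.$$

**(S)** The map $\theta\mapsto P_\theta|_{\mathcal F_{Q_n}}$ is $C^1$ in total variation, with gradient $S_{Q_n}(\theta)P_\theta$. For every $m$,
$$\|S_{Q_n}(\theta)\|_{L^m(P_\theta)}\le C_m n^{d/2}.$$

By translation and conditional expectation, every bounded Borel set $A$ then has a score $S_A$. It satisfies
$$E_\theta S_A=0,\qquad S_A=E_\theta[S_B\mid\mathcal F_A]\quad(A\subset B),\qquad \nabla E_\theta f=E_\theta[fS_A] \tag{1}$$
for bounded $\mathcal F_A$-measurable $f$.

The observation window is $W_n=nW$, where $W\subset[0,1)^d$ is a Borel set of positive volume with Lebesgue-null boundary. Let $p_\theta$ be the likelihood of $X\cap W_n$, in its version continuous in $\theta$ (Lemma 7). Put
$$I_n(\theta)=n^{-d}E_\theta[S_{Q_n}S_{Q_n}^{\mathsf T}],\qquad \Delta_n(\theta)=|W_n|^{-1/2}S_{W_n}(\theta).$$
Given $\theta_0$, write $P_0=P_{\theta_0}$, $\theta_n(h)=\theta_0+h|W_n|^{-1/2}$ and $Z_n(h)=p_{\theta_n(h)}/p_{\theta_0}$.

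### Results

**Theorem 1.** *Assume (M) and (S).*

*(a) The limit $I(\theta)=\lim_n I_n(\theta)$ exists for every $\theta$. Its trace $\iota$ is locally bounded and lower semicontinuous.*

*(b) For every $\theta$, $\Delta_n(\theta)\Rightarrow N(0,I(\theta))$ under $P_\theta$.*

*(c) Call $\theta_0$ regular if it is a Lebesgue point of $\iota$, that is, if $r^{-k}\int_{|\theta-\theta_0|<r}|\iota(\theta)-\iota(\theta_0)|\,d\theta\to0$ as $r\to0$. At a regular point, for every $R$,*
$$\sup_{|h|\le R}\Big|\log Z_n(h)-h\cdot\Delta_n(\theta_0)+\tfrac12h^{\mathsf T}I(\theta_0)h\Big|\to0\quad\text{in }P_0\text{-probability}.$$
*The regular points have full Lebesgue measure and contain a dense $G_\delta$ set.*

Section 5 gives a model satisfying (M) and (S) in which LAN fails at one parameter.

**Theorem 2.** *Assume (M) and (S). Let $\theta_0$ be a regular interior point of a compact set $\Theta_*\subset\Theta$. Suppose that $I=I(\theta_0)$ is nonsingular and that $P_\theta\ne P_0$ for all other $\theta\in\Theta_*$. Take all maxima over $\Theta_*$.*

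*(a) The maximum likelihood estimator is asymptotically normal and efficient:*
$$|W_n|^{1/2}(\hat\theta_n-\theta_0)=I^{-1}\Delta_n(\theta_0)+o_{P_0}(1)\Rightarrow N(0,I^{-1}).$$

*(b) Take a prior on $\Theta_*$ whose density is bounded, and continuous and positive at $\theta_0$. The posterior law of $|W_n|^{1/2}(\theta-\hat\theta_n)$ converges to $N(0,I^{-1})$ in total variation, in probability.*

*(c) Under $P_{\theta_n(h)}$, the statistic $2\log(\max p_\theta/p_{\theta_0})$ converges in law to $\chi_k^2$ with noncentrality $h^{\mathsf T}Ih$.*

*(d) For two independent patterns with likelihoods $p,p'$ and parameters $\theta_n(h),\theta_n(h')$, the statistic*
$$2\log\frac{\max p_\theta\cdot\max p'_\theta}{\max (p_\theta p'_\theta)}$$
*converges in law to $\chi_k^2$ with noncentrality $\frac12(h-h')^{\mathsf T}I(h-h')$.*

*The tests in (c) and (d) are locally asymptotically maximin. That is, no tests of the same asymptotic level have a larger minimal limiting power over the local alternatives with a given noncentrality.*

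**Theorem 3.** *Conditions (M) and (S) hold for the following models.*

*(a) **Poisson cluster processes.** The parent intensity $\kappa_\theta>0$ is $C^1$. The law of the finite cluster, relative to its parent, is $C^1$ in total variation. Its score and its radius have bounded moments of every order.*

*(b) **Log-Gaussian Cox processes.** The log-intensity is $\beta_\theta+a_\theta*\xi$, where $\xi$ is white noise. The map $\theta\mapsto(\beta_\theta,a_\theta)\in\mathbb R\times L^2(\mathbb R^d)$ is $C^1$, and $\int(1+|y|)^q(a_\theta^2+|\nabla_\theta a_\theta|^2)\,dy\le C_q$ for every $q$.*

*(c) **Determinantal processes.** The kernel $\int\varphi_\theta(\omega)e^{2\pi i\omega\cdot(x-y)}d\omega$ decays faster than every power of $|x-y|$. The function $\varphi_\theta(\omega)$ is $C^1$ in $\theta$ and satisfies $0<\varphi_\theta\le1-\delta$ with $\delta>0$. For every $m$ and every compact parameter set, $\int\sup_\theta(1+|\nabla_\theta\log\varphi_\theta|^m)\varphi_\theta\,d\omega<\infty$.*

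*(d) **Local random transformations** of any model satisfying (M) and (S). This means a fixed shift-equivariant function of $X$ and of an independent i.i.d. lattice field with fixed law, whose output in each cell depends only on the input within a bounded distance.*

*In cases (b) and (c), $\iota$ is continuous, so every parameter is regular.*

**Corollary 4.** *The conclusions of Theorem 2 hold:*

* *at every parameter of the log-Gaussian Cox process with Matérn or Gaussian covariance;*
* *at every parameter of the determinantal process with Matérn or Gaussian kernel and less than maximal intensity;*
* *at almost every parameter of the Thomas process.*

*All parameters may be unknown, including the Matérn smoothness.*

These results are parametric and do not cover slowly decaying correlations. I do not know whether the Thomas process has exceptional parameters. By Theorem 1(b), its score test has a χ² null limit at every parameter.

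**Method.** Fisher information is almost superadditive over separated blocks, so the information per unit volume converges. Large blocks therefore capture nearly all of it. By a projection argument, the exact score is then close in $L^2$ to a sum of block scores, however nonlocal its formula may be. Lebesgue's differentiation theorem supplies the uniformity in $\theta$ that LAN requires.

Superadditivity of information is a classical idea; see for example [4]. The passage from LAN to estimators follows Ibragimov and Has'minskii [10]. Section 6 uses a variational form of the Helffer–Sjöstrand representation [9].

## 2. Preliminaries

**Lemma 5.** *Suppose that $P_j\to P$ and $s_jP_j\to sP$ in total variation, and that $E_js_j^4$ and $Es^4$ are bounded. Then $E_js_j^2\to Es^2$. In particular, each $I_n$ is continuous.*

*Proof.* Take densities with respect to a common measure. Every subsequence has a further subsequence along which $p_j\to p$ and $s_jp_j\to sp$ almost everywhere. Along it, $s_j\to s$ on $\{p>0\}$, so $E_j[s_j^2\wedge T]\to E[s^2\wedge T]$. The truncation errors are $O(1/T)$. ∎

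Fix integers $\ell'\ge\ell$, and call the sets $z+Q_\ell$, $z\in\ell'\mathbb Z^d$, *blocks*. For an $\mathcal F_{Q_\ell}$-measurable function $f$, possibly vector-valued, let $f_z$ be its translate. Let $f(A)$ be the sum of the $f_z$ over the blocks contained in $A$. A bar denotes centring under $P_\theta$.

**Lemma 6.** *If $f$ is bounded, then $\|\bar f(A)\|_m\le C_{f,m}|A|^{1/2}$. The covariance of $|W_n|^{-1/2}\bar f(W_n)$ converges locally uniformly to the continuous function*
$$\Gamma_f(\theta)=(\ell')^{-d}\sum_z\operatorname{Cov}_\theta(f,f_z),$$
*and $|W_n|^{-1/2}\bar f(W_n)\Rightarrow N(0,\Gamma_f(\theta))$.*

*Proof.* Consider $j\ge2$ blocks whose centres have diameter $D>0$. They split into two nonempty groups whose centres are at distance at least $D/j$. By (M), each mixed moment factorizes across the two groups up to an error $O((1+D)^{-q})$.

The joint cumulant is a polynomial in these moments that vanishes under exact factorization. It is therefore $O((1+D)^{-q})$ as well. Summing over blocks shows that every cumulant of $\bar f(A)$ is $O(|A|)$. This gives the moment bounds.

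The covariance series converges locally uniformly, and boundary blocks are negligible because $|\partial W|=0$. The central limit theorem follows by the method of moments. ∎

**Lemma 7.** *Fix $m>2k$. The likelihood has a version continuous in $\theta$. On a cube of bounded size that $\theta_n$ maps into a fixed compact subset of $\Theta$, the $\frac12$-Hölder constant of $Z_n^{1/m}$ is bounded in $L^m(P_0)$, uniformly in $n$ and in the cube.*

*Proof.* Continuity in total variation provides a dominating probability measure $\mu$. Along a segment from $\theta$ to $\theta'$, the densities $p_t$ have an absolutely continuous version, and
$$\big|\partial_t(p_t+\varepsilon)^{1/m}\big|\le m^{-1}|\theta-\theta'|\,|S_{W_n}|\,p_t^{1/m}.$$
Integrate, apply Minkowski's inequality and (S), and let $\varepsilon\to0$. This gives
$$\|p_\theta^{1/m}-p_{\theta'}^{1/m}\|_{L^m(\mu)}\le C|W_n|^{1/2}|\theta-\theta'|.$$
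Hence $\|Z_n(h)^{1/m}-Z_n(h')^{1/m}\|_{L^m(P_0)}\le C|h-h'|$. Both claims follow from Kolmogorov's continuity theorem, since $1-k/m>\frac12$. ∎

## 3. Proof of Theorem 1

### Superadditivity

Take $\ell'=\ell+\lceil\sqrt\ell\,\rceil$. Suppose that $f$ is scalar, $\mathcal F_{Q_\ell}$-measurable and satisfies $\|f\|_4\le C\ell^{d/2}$. Davydov's inequality states that $|\operatorname{Cov}(U,V)|\le8\alpha^{1/2}\|U\|_4\|V\|_4$. Together with (M) for $q=8d$, it gives
$$\sum_{z\ne0}|\operatorname{Cov}(f,f_z)|\le C\ell^{2d}\sum_{j\in\mathbb Z^d\setminus\{0\}}(\sqrt\ell\,|j|)^{-4d}\le C. \tag{2}$$

Fix a unit vector $a$. Put $i_n=a^{\mathsf T}I_na$ and $f=a\cdot S_{Q_\ell}$, and let $N$ be the number of blocks in $Q_n$. By (1) and (2),
$$E[(a\cdot S_{Q_n})f(Q_n)]=N\ell^di_\ell,\qquad Ef(Q_n)^2\le N(\ell^di_\ell+C).$$
Therefore
$$0\le E\big(a\cdot S_{Q_n}-f(Q_n)\big)^2\le n^di_n-N\ell^di_\ell+CN.$$
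Now $N/n^d\to(\ell')^{-d}$, and $i_\ell\le C$ by (S). It follows that $\liminf_n i_n\ge i_\ell-C\ell^{-1/2}$. Letting $\ell\to\infty$ shows that $i_n$ converges.

Thus $I$ exists. With $\iota_\ell=\operatorname{tr}I_\ell$, we also have
$$\iota_\ell\le\iota+C\ell^{-1/2}. \tag{3}$$
Locally, $\iota=\sup_\ell(\iota_\ell-C\ell^{-1/2})$ is a supremum of continuous functions. This proves (a).

### The score is nearly a sum of local terms

For bounded $\mathbb R^k$-valued $f$, let $D_f(\theta)$ be $(\ell')^{-d}$ times the Jacobian of $\theta\mapsto E_\theta f$.

**Lemma 8.** *Fix any $\theta_0$ and $\varepsilon\in(0,1)$. There are $\ell$, a bounded $f$ and a neighbourhood $U$ of $\theta_0$ such that, for all large $n$ and all $\theta\in U$,*
$$E_\theta|S_{W_n}(\theta)-\bar f(W_n)|^2\le n^d\big(\iota(\theta)-\iota(\theta_0)+\varepsilon\big). \tag{4}$$
*Moreover, $D_f(\theta_0)$ and $\Gamma_f(\theta_0)$ are within $C\sqrt\varepsilon$ of $I(\theta_0)$, with $C$ independent of $\varepsilon$.*

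*Proof.* The function $\Phi_f=2\operatorname{tr}D_f-\operatorname{tr}\Gamma_f$ is continuous. By (1) and Lemma 6, locally uniformly,
$$n^{-d}E_\theta|S_{Q_n}-\bar f(Q_n)|^2=\iota_n(\theta)-\Phi_f(\theta)+o(1).$$

Take $f=S_{Q_\ell}(\theta_0)\mathbf 1\{|S_{Q_\ell}(\theta_0)|\le T\}$. By (2),
$$\liminf_{T\to\infty}\Phi_f(\theta_0)\ge(\ell')^{-d}\big(\ell^d\iota_\ell(\theta_0)-C\big).$$
Choose $\ell$, then $T$, then $U$, so that $\Phi_f>\iota(\theta_0)-\varepsilon/3$ on $U$. By (3), inequality (4) holds for $Q_n$, with $\varepsilon/2$ in place of $\varepsilon$.

At $\theta_0$, the matrices $D_f$ and $\Gamma_f$ are the limits of $n^{-d}E[\bar f(Q_n)S_{Q_n}^{\mathsf T}]$ and $n^{-d}E[\bar f(Q_n)\bar f(Q_n)^{\mathsf T}]$. The last assertion follows by Cauchy–Schwarz.

For a general window,
$$S_{W_n}-\bar f(W_n)=E_\theta[S_{Q_n}-\bar f(Q_n)\mid\mathcal F_{W_n}]+E_\theta[\bar f(Q_n)-\bar f(W_n)\mid\mathcal F_{W_n}].$$
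It suffices to show that the last term has $L^2$ norm $o(n^{d/2})$, uniformly in $\theta$. Among the blocks it involves, only $o(n^d)$ lie within distance $\sqrt n$ of $W_n$, and Lemma 6 handles their sum. For each other block, (M) gives
$$\|E_\theta[\bar f_z\mid\mathcal F_{W_n}]\|_2^2=E_\theta\big[\bar f_z\cdot E_\theta[\bar f_z\mid\mathcal F_{W_n}]\big]\le C_{f,q}\,n^{d-q/2}.$$
For large $q$, the sum of these norms tends to zero. ∎

Apply (4) at $\theta=\theta_0$, use Lemma 6, and let $\varepsilon\to0$. This proves (b).

### Integrating the score

Let $\theta_0$ be regular, and write $I=I(\theta_0)$ and $\Delta_n=\Delta_n(\theta_0)$. With $f$ from Lemma 8, set
$$Y_n=|W_n|^{-1/2}\big(f(W_n)-E_0f(W_n)\big),\qquad e_n(u)=|\iota(\theta_n(u))-\iota(\theta_0)|.$$
Uniformly for $|u|\le R$, we have $E_{\theta_n(u)}Y_n\to D_f(\theta_0)u$. So, for large $n$, Lemma 8 gives
$$E_{\theta_n(u)}\big|\Delta_n(\theta_n(u))-Y_n+Iu\big|\le C_R\,(e_n(u)+\varepsilon)^{1/2}. \tag{5}$$

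Fix $|h|\le R$ and $M\ge1$, and consider
$$g_t=p_{\theta_n(th)}\exp\big(-th\cdot Y_n+\tfrac12t^2h^{\mathsf T}Ih\big)\mathbf 1\{|Y_n|\le M\},\qquad 0\le t\le1.$$
This path is $C^1$ in $L^1(\mu)$, with derivative $g_t\,h\cdot(\Delta_n(\theta_n(th))-Y_n+tIh)$. By (5),
$$\|g_1-g_0\|_{L^1(\mu)}\le C_{R,M}\int_0^1(e_n(th)+\varepsilon)^{1/2}dt.$$

Put $Z_n^*(h)=\exp(h\cdot\Delta_n-\frac12h^{\mathsf T}Ih)$. We have $E_0|Y_n-\Delta_n|^2\le C\varepsilon$ and $P_0(|Y_n|\vee|\Delta_n|>M)\le C/M^2$. Consequently
$$E_0\big[|Z_n(h)-Z_n^*(h)|\wedge1\big]\le\frac C{M^2}+C_{R,M}\int_0^1(e_n(th)+\varepsilon)^{1/2}dt,$$
with constants independent of $\varepsilon$.

Regularity implies that $\int_{|h|\le R}e_n(th)\,dh\to0$ for each $t>0$. Integrate the last display over $h$. Let $n\to\infty$, then $\varepsilon\to0$, then $M\to\infty$. We obtain
$$E_0\int_{|h|\le R}|Z_n(h)-Z_n^*(h)|\wedge1\;dh\to0.$$

By Lemma 7, $Z_n-Z_n^*$ is tight in the space of continuous functions on the ball. Every weak limit is zero, so the convergence is uniform in probability. Since $\sup_{|h|\le R}|\log Z_n^*(h)|$ is tight, we may take logarithms. This proves the expansion in (c).

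Finally, almost every point is a Lebesgue point of $\iota$. The continuity points of a finite semicontinuous function form a dense $G_\delta$ set. ∎

## 4. Proof of Theorem 2

We first find a bounded, local, vector-valued function $g$ such that
$$|E_\theta g-E_0g|\ge c|\theta-\theta_0|\qquad(\theta\in\Theta_*).$$
Near $\theta_0$, the function $f$ of Lemma 8 works, because $D_f(\theta_0)$ is invertible for small $\varepsilon$. Every other $P_\theta$ differs from $P_0$ on some local event. By continuity and compactness, it suffices to append finitely many indicators to $f$.

Let $U_n=\theta_n^{-1}(\Theta_*)$ and $A_n=\{|g(W_n)-E_0g(W_n)|\le M|W_n|^{1/2}\}$. Lemma 6 gives $P_0(A_n^c)\le C/M^2$. For $u\in U_n$ with $|u|\ge CM$, it also gives
$$E_0[Z_n(u);A_n]\le P_{\theta_n(u)}(A_n)\le C_q|u|^{-q}.$$

Let $j\in\mathbb Z^k$ be large. In $(j+[0,1]^k)\cap U_n$, choose a $|j|^{-4}$-net with $O(|j|^{4k})$ points. Suppose that $Z_n^{1/m}>2/|j|$ somewhere in this set. Then either $Z_n>|j|^{-m}$ at a net point, or the Hölder constant of Lemma 7 exceeds $|j|$. The probability that this happens together with $A_n$ is at most
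$$C|j|^{4k+m-q}+C|j|^{-m}.$$
Take $q=4k+2m$, sum over $j$, and finally let $M\to\infty$. This yields
$$\lim_{R\to\infty}\limsup_n P_0\big(Z_n(u)>(3/|u|)^m\text{ for some }u\in U_n,\ |u|\ge R\big)=0. \tag{6}$$

Since $Z_n(0)=1$, the maximizers of $Z_n$ are tight. The same holds for the product of two independent copies of $Z_n$. Theorem 1(c) now gives (a).

The function $|u|^{-m}$ is integrable at infinity. Hence (6) and Theorem 1(c) give $\int|Z_n\mathbf 1_{U_n}-Z_n^*|\,du\to0$ in probability, which implies (b).

Under $P_0$, and up to $o_P(1)$, the statistics in (c) and (d) equal
$$\Delta_n^{\mathsf T}I^{-1}\Delta_n\qquad\text{and}\qquad\tfrac12(\Delta_n-\Delta_n')^{\mathsf T}I^{-1}(\Delta_n-\Delta_n').$$
LAN implies contiguity, and Le Cam's third lemma gives $\Delta_n\Rightarrow N(Ih,I)$ under $P_{\theta_n(h)}$. This proves (c) and (d).

Efficiency and the maximin property are the standard consequences of LAN and these expansions [24, Chapters 8 and 15; 16, Chapter 13]. For the upper bound on power in (d), restrict to $h'=-h$. ∎

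## 5. Cluster processes, transformations and a counterexample

Apply a fixed Markov kernel to a family that is $C^1$ in total variation. The new family is again $C^1$, and its score is a conditional expectation of the old score. It therefore suffices to check (S) with latent variables included.

Let $\Pi(\nu)$ be the law of a Poisson process $\zeta$ with finite intensity measure $\nu$ on a space $E$. Finite signed measures on configurations form a Banach algebra under superposition, denoted by $*$. In this algebra, $\Pi(\nu)=\exp_*(\nu-\nu(E)\delta_\emptyset)$. So $\Pi$ is smooth, with $\Pi'(\nu)\gamma=\Pi(\nu)*(\gamma-\gamma(E)\delta_\emptyset)$. For positive $\nu,\nu'$ this gives
$$\|\Pi'(\nu)\|\le2,\qquad\|\Pi'(\nu)-\Pi'(\nu')\|\le4\|\nu-\nu'\|. \tag{7}$$
By the Mecke formula, the score in the direction $w\nu$ is $\int w\,d(\zeta-\nu)$. Its cumulant of order $j\ge2$ is $\int w^jd\nu$.

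**Proof of Theorem 3(a).** Let $s_\theta$ be the cluster score and $\rho$ the cluster radius. The pairs (parent, cluster) that contribute a point to $Q_n$ form a Poisson process on a set that does not depend on $\theta$. Call its intensity measure $\nu_\theta$.

Given the cluster, the parent ranges over a set of volume at most $(n+2\rho)^d$. Hence, with $w=\nabla\log\kappa_\theta+s_\theta$,
$$\int|w|^jd\nu_\theta\le\kappa_\theta E[|w|^j(n+2\rho)^d]\le C_jn^d.$$
The restriction of $\nu_\theta$ to $\{\rho\le T\}$ is $C^1$, and the moment bounds let us send $T\to\infty$ locally uniformly. So $\nu_\theta$ is $C^1$ with gradient $w\nu_\theta$. The cumulant bounds now give (S).

The expected number of clusters meeting both $A$ and $B$ is at most
$$\epsilon=\kappa_\theta|A||B|\,E\big[(1+2\rho)^d;\ 2\rho\ge\operatorname{dist}(A,B)\big].$$
Deleting these clusters makes the two restrictions independent. Thus $\alpha_\theta(A,B)\le3\epsilon$, which gives (M). ∎

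**Proof of Theorem 3(d).** Condition (S) follows from the remark on Markov kernels. Output events in distant sets $A,B$ are conditionally independent given $X$. Their conditional probabilities are $[0,1]$-valued functions of $X$ in bounded enlargements of $A$ and $B$. This gives (M). ∎

**Exceptional parameters can occur.** Let $\sigma_z,\tau_z$, $z\in\mathbb Z^d$, be independent signs with mean $\theta\in(-1,1)$. In cell $z$, record $\tau_z$ and the products $\sigma_z\sigma_{z+e_i}$, $1\le i\le d$. To obtain a point process, encode this symbol by a number of uniform points in the cell. The model is identifiable and, as a local transformation of an i.i.d. field, satisfies (M) and (S).

The data in $Q_n$ determine $\tau$ on $n^d$ sites. They determine $\sigma$, up to one global sign, on $n^d(1+o(1))$ sites. At $\theta_0=0$, the finite-dimensional limits of $Z_n$ are therefore those of
$$e^{hV-h^2}\cosh(hU),$$
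with $U,V$ independent standard normal variables. For $h\ne0$, the limit of $\log Z_n(h)+\log Z_n(-h)$ is not constant. So LAN fails at $0$.

## 6. Log-Gaussian Cox processes

A dot denotes the derivative in a fixed coordinate $\theta_i$. Put $a_x=a_\theta(x-\cdot)$ and $b_x=\dot a_x$. In this section, norms and inner products of such functions are those of $L^2(\mathbb R^d)$. Write
$$Y_x=\beta+\langle a_x,\xi\rangle,\qquad\Lambda_x=e^{Y_x},\qquad T_A=\int_A\dot Y_x\,(X(dx)-\Lambda_xdx).$$

**Condition (S).** For a cube $B$, the map $\theta\mapsto\Lambda|_B\in L^1(B)$ is $C^1$ in mean square. By (7), the law of $(\xi,X\cap B)$ is $C^1$, with score component $T_B$. Given $\xi$, the cumulants of $T_B$ of order $j\ge2$ are $\int_B\dot Y_x^j\Lambda_xdx$. All their $L^p$ norms are $O(|B|)$. Hence $\|T_B\|_m\le C|B|^{1/2}$.

**Condition (M).** Replace $Y$ by the step function taking its values at the corners of a fine grid of cubes $C_j$. By (7), the local laws converge in total variation as the mesh tends to zero.

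The conditional probability of an event is now a function $F$ of finitely many values $y_j$, and $|\partial_jF|\le|C_j|e^{y_j}$. Apply the Gaussian covariance identity
$$\operatorname{Cov}(F,F')=\int_0^1\sum_{j,j'}\operatorname{Cov}(Y_j,Y_{j'})\,E\big[\partial_jF(Y)\,\partial_{j'}F'(tY+\sqrt{1-t^2}\,\tilde Y)\big]dt,$$
where $\tilde Y$ is an independent copy of $Y$. It gives
$$\alpha_\theta(A,B)\le E[\Lambda_0^2]\int_A\int_B|\langle a_x,a_y\rangle|\,dx\,dy.$$
This proves (M).

**Continuity of $\iota$.** For a cube $B$, define the missing information
$$\mathcal M(B)=E\operatorname{Var}(T_B\mid X\cap B)=|B|\,E[\dot Y_0^2\Lambda_0]-ES_{B,i}^2.$$
We shall prove that
$$\mathcal M(Q_n)\ge\ell^{-d}\sum_B\mathcal M(B)-o(1)\,n^d. \tag{8}$$
Here $B$ runs over all lattice translates of $Q_\ell$ contained in $Q_n$. In this section, $o(\cdot)$ refers to $\ell\to\infty$, uniformly in $n$ and locally uniformly in $\theta$.

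Letting $n\to\infty$ in (8) and summing over $i$ gives $\iota\le\iota_\ell+o(1)$. Together with (3), this shows that $\iota_\ell\to\iota$ locally uniformly. So $\iota$ is continuous.

*Step 1: reduction to finite dimension.* Project $a_x$ and $b_x$ onto the space $H_J$ of functions supported in $[-J,J)^d$ and constant on dyadic cubes of side $2^{-J}$. By (7) and Lemma 5, the missing information of each cube converges to its original value as $J\to\infty$. So it suffices to prove (8) in the projected model, uniformly in $J$. Now $\xi$ is a standard Gaussian vector in $H_J$.

For fixed $X$, the gradient of $T_A$ in $\xi$ is
$$G_A=\int_Ab_x\,(X(dx)-\Lambda_xdx)-\int_Aa_x\dot Y_x\Lambda_xdx.$$
For $v\in H_J$, unions of cells $A,U$ and a cell $c$, we have
$$\int\langle a_x,v\rangle^2dx\le C|v|^2,\qquad\|G_A\|_4\le C|A|^{1/2}, \tag{9}$$
$$|\mathbf 1_Ua_x|+|\mathbf 1_Ub_x|\le\frac{C_q}{(1+\operatorname{dist}(x,U))^q},\qquad\|\mathbf 1_UG_c\|_2\le\frac{C_q}{(1+\operatorname{dist}(c,U))^q}. \tag{10}$$

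The first bound in (9) is Young's inequality, since $a_\theta\in L^1$. Its dual form controls the second integral in $G_A$. The first integral has conditional fourth moment at most $3(\int_A|b_x|^2\Lambda_xdx)^2+\int_A|b_x|^4\Lambda_xdx$. The bounds (10) follow from the decay hypothesis, because the projection commutes with $\mathbf 1_U$.

*Step 2: a variational formula.* For any cube $B$, the conditional law $\pi$ of $\xi$ given $X\cap B$ has density proportional to $e^{-V}$, where
$$V=\tfrac12|\xi|^2-\int_BY_x\,X(dx)+\int_B\Lambda_xdx,\qquad\nabla^2V=\mathrm{Id}+\int_B\Lambda_x\,a_x\otimes a_x\,dx.$$
For a bounded Lipschitz vector field $v$, put $\delta v=\langle v,\nabla V\rangle-\operatorname{div}v$. Integration by parts gives $E_\pi\delta v=0$, $E_\pi[T_B\,\delta v]=E_\pi\langle v,G_B\rangle$, and
$$E_\pi(\delta v)^2=E_\pi\big[\langle v,\nabla^2V\,v\rangle+\operatorname{tr}((\nabla v)^2)\big].$$

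The last trace is at most $\|\nabla v\|_{HS}^2$, with equality for gradient fields. Also, for a smooth positive density $\pi$, the functions $\delta\nabla u$ with $u\in C_c^\infty$ are dense in the mean-zero subspace of $L^2(\pi)$; see for example [6]. Therefore
$$\mathcal M(B)=\sup_v\mathcal E_B(v),\qquad\mathcal E_B(v)=2E\langle v,G_B\rangle-\mathcal Q_B(v), \tag{11}$$
where
$$\mathcal Q_B(v)=E\Big[|v|^2+\|\nabla v\|_{HS}^2+\int_B\Lambda_x\langle a_x,v\rangle^2dx\Big].$$
The supremum is over bounded fields $v(\xi,X\cap B)$ that are uniformly Lipschitz in $\xi$. To approach it measurably, choose for each configuration the best of finitely many gradients from a countable dense family containing zero.

*Step 3: localizing a near-optimal field.* Let $B$ be a translate of $Q_\ell$. Put $r=\lceil\sqrt\ell\,\rceil$ and $M=\ell^{1/4}$. Let $B^+$ and $B^{++}$ be $B$ enlarged on every side by $r$ and $2r$.

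Choose $w$ with $\mathcal E_B(w)\ge\mathcal M(B)-1\ge-1$. By (9), $\mathcal Q_B(w)\le C\ell^d$.

Project $w$ radially onto the ball of radius $M\ell^{d/2}$. This does not increase $\mathcal Q_B$. It changes the linear term by at most
$$2\|w\|_2\|G_B\|_4\,P(|w|>M\ell^{d/2})^{1/4}\le C\ell^dM^{-1/2}.$$

Next multiply by $\mathbf 1_{B^+}$. The first two terms of $\mathcal Q_B$ do not increase. By (10), the remaining terms of $\mathcal E_B$ change by $O(1)$. We obtain a field $v_B$, with values supported in $B^+$, such that
$$|v_B|\le M\ell^{d/2},\qquad\mathcal Q_B(v_B)\le C\ell^d,\qquad\mathcal E_B(v_B)\ge\mathcal M(B)-o(\ell^d). \tag{12}$$

*Step 4: averaging.* We use $v=\ell^{-d}\sum_Bv_B$ in (11) for $Q_n$.

For the linear term, split $Q_n\setminus B$ along $B^{++}$. By (9) and (10), $\|\mathbf 1_{B^+}G_{Q_n\setminus B}\|_2\le C(r\ell^{d-1})^{1/2}$. Hence
$$E\langle v,G_{Q_n}\rangle\ge\ell^{-d}\sum_BE\langle v_B,G_B\rangle-o(1)\,n^d. \tag{13}$$

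Each point lies in at most $(\ell+2r)^d$ of the sets $B^+$. Cauchy–Schwarz therefore gives
$$|v|^2+\|\nabla v\|_{HS}^2\le(1+2r/\ell)^d\,\ell^{-d}\sum_B\big(|v_B|^2+\|\nabla v_B\|_{HS}^2\big).$$

For the remaining term, write $\langle a_x,v\rangle=u_1+u_2+u_3$. These collect the terms with $x\in B$, with $x\in B^{++}\setminus B$, and with $x\notin B^{++}$, respectively.

* The sum $u_1$ has at most $\ell^d$ terms. So
$$E\int\Lambda u_1^2\le\ell^{-d}\sum_BE\int_B\Lambda_x\langle a_x,v_B\rangle^2dx\le Cn^d.$$
* The sum $u_2$ has at most $Cr\ell^{d-1}$ terms. Splitting at $\Lambda_x=M$ and using (9) and (12),
$$E\int_{B^{++}}\Lambda_x\langle a_x,v_B\rangle^2dx\le CM\ell^d+CM^2\ell^{2d}\sup_xE[\Lambda_x;\Lambda_x>M]\le CM\ell^d.$$
Thus $E\int\Lambda u_2^2\le C(Mr/\ell)\,n^d=o(1)\,n^d$.
* By (10) and (12), $|u_3|\le C/\ell$.

Combining these bounds gives $\mathcal Q_{Q_n}(v)\le\ell^{-d}\sum_B\mathcal Q_B(v_B)+o(1)\,n^d$. With (11)–(13), this proves (8) and Theorem 3(b). ∎

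## 7. Determinantal processes

Poinas, Delyon and Lavancier [20] show that, for a determinantal process with Hermitian kernel, $\alpha(A,B)$ is at most the integral over $A\times B$ of the squared modulus of the kernel. This gives (M).

### A determinant identity

Fix $Q=Q_n$. For real $\psi\in L^1(\mathbb R^d)$, let $[\psi]$ be the operator on $L^2(Q)$ with kernel $\int\psi(\omega)e^{2\pi i\omega\cdot(x-y)}d\omega$. It is positive when $\psi\ge0$, and
$$\|[\psi]\|\le\|\psi\|_\infty,\qquad\|[\psi]\|_{\rm tr}\le|Q|\,\|\psi\|_1,\qquad\|[\psi]\|_{HS}^2\le|Q|\,\|\psi\|_2^2.$$
Put
$$R=(1-[\varphi])^{-1},\qquad L=R-1,\qquad M_g=R[g\varphi]R.$$
The operators $L$ and $M_g$ are of trace class and have continuous kernels. Also $M_1=L(1+L)\le\delta^{-1}L$.

For an operator $D$ with continuous kernel, let $D_X$ be its kernel matrix on $X\cap Q$. Operator inequalities pass to these matrices. Since $\varphi>0$, the matrix $L_X\ge[\varphi]_X$ is positive definite.

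By Macchi's formula [17], $X\cap Q$ has density $e^{|Q|}\det L_X/\det(1+L)$ with respect to the unit Poisson process. Write $\tilde D=L_X^{-1/2}D_XL_X^{-1/2}$. For trace-class $D$ with continuous kernel, the Fredholm expansion gives
$$E\det(1+t\tilde D)=\det\big(1+t(1+L)^{-1}D\big). \tag{14}$$
For $D\ge0$, both sides are power series in $t$ with nonnegative coefficients. Hence
$$E\operatorname{tr}\tilde D=\operatorname{tr}\big((1+L)^{-1}D\big)\le\operatorname{tr}D. \tag{15}$$
Taking $D=L$ in (14) shows that $N=X(Q)$ satisfies $E(1+t)^N\le e^{Ct|Q|}$ for $t\ge0$. In particular, $EN^m\le C_m|Q|^m$.

Let $A_g=\tilde M_g$ and $T(g)=\operatorname{tr}A_g$. The definition of $[\psi]$ shows that $A_g=V^*gV$ for a linear map $V:\mathbb C^N\to L^2(\mathbb R^d)$. Here $V^*V=A_1\le\delta^{-1}$. So $T$ is integration against a random positive measure, and
$$T(1)\le N/\delta,\qquad\|A_g\|\le\|g\|_\infty/\delta,\qquad A_g^2\le A_{g^2}/\delta,\qquad ET(|g|)\le C|Q|\int|g|\varphi. \tag{16}$$

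A dot again denotes the derivative in $\theta_i$. Put $\eta=\dot\varphi/\varphi$. Then $\dot L=M_\eta$, so by (15) the score component is $T(\eta)-ET(\eta)$.

### Condition (S)

Suppose that $\|g\|_\infty\le\delta/2$. Apply (14) with $D=M_g$ and $t=1$. On the left use $\log(1+y)\ge y-y^2$ for $|y|\le\frac12$, and on the right use $\log(1+y)\le y$. This gives
$$Ee^{T(g-g^2/\delta)}\le e^{ET(g)}.$$
Given $\|f\|_\infty\le\delta/4$, take $g=f+4f^2/\delta$. Then $|g|\le2|f|$ and $g-g^2/\delta\ge f$. Hence
$$Ee^{T(f)-ET(f)}\le\exp\Big(C|Q|\int f^2\varphi\Big). \tag{17}$$
Scaling $f$ to zero, and then using truncation and Fatou's lemma, we obtain
$$\operatorname{Var}T(f)\le C|Q|\int f^2\varphi\qquad\text{for all }f\in L^2(\varphi). \tag{18}$$

Split $\eta=\eta_1+\eta_2$, where $\eta_1=\eta\,\mathbf 1\{|\eta|\le\frac\delta4|Q|^{1/2}\}$. Applying (17) to $\pm|Q|^{-1/2}\eta_1$ gives $\|T(\eta_1)-ET(\eta_1)\|_m\le C_m|Q|^{1/2}$.

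For the other part, Hölder's inequality for the measure $T$ and then Cauchy–Schwarz give
$$E\,T(|\eta_2|)^m\le\big(ET(1)^{2m-1}\big)^{1/2}\big(ET(|\eta_2|^{2m})\big)^{1/2}\le C|Q|^m\Big(\int|\eta_2|^{2m}\varphi\Big)^{1/2}.$$
This is bounded, because the last integral decays faster than every power of $|Q|$. The moment bound in (S) follows.

The density is pointwise $C^1$ in $\theta$. Scheffé's lemma and the moment bound make its gradient locally uniformly integrable. So the density is $C^1$ in $L^1$, and (S) holds.

### Continuity of $\iota$

Fix a bounded $g$ that does not depend on $\theta$. We claim that $|Q|^{-1}\operatorname{Var}_\theta T(g)$ is locally Lipschitz in $\theta$, uniformly in $Q$.

Compare the coefficients of $t^2$ in (14). This is justified by (16) and the exponential moments of $N$. We get
$$\operatorname{Var}T(g)=E\Psi-\operatorname{tr}\big(([g\varphi]R)^2\big),\qquad\Psi=\operatorname{tr}A_g^2.$$
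The last trace has derivative $O(|Q|)$, by the trace-norm bounds above. The derivative of $E\Psi$ is $\operatorname{Cov}(\Psi,S_{Q,i})+E\dot\Psi$. We show that each of these terms is $O(|Q|)$. The same bounds justify the differentiation, in integrated form, by Fubini's theorem.

*The covariance.* The eigenvalues of $A_g$ are those of the pencil $((M_g)_X,L_X)$. They lie in $[-a,a]$, where $a=\|g\|_\infty/\delta$. By the min–max principle, they interlace when a point is added. Treating positive and negative parts separately, we see that $\Psi$ changes by at most $2a^2$.

Pemantle and Peres [19, Theorem 3.5] prove that a 1-Lipschitz function $F$ of a determinantal process satisfies
$$P(|F-EF|\ge t)\le5\exp\Big(-\frac{t^2}{16(t+2EN)}\Big).$$
Therefore $\operatorname{Var}\Psi\le C|Q|$, and $|\operatorname{Cov}(\Psi,S_{Q,i})|\le C|Q|$.

*The derivative at fixed $X$.* We have
$$\dot\Psi=2\operatorname{tr}\big(A_g\widetilde{\dot M_g}\big)-2\operatorname{tr}(A_g^2A_\eta),\qquad\dot M_g=M_{g\eta}+\dot L[g\varphi]R+R[g\varphi]\dot L.$$
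Now $\pm A_\eta\le A_{|\eta|}$, and
$$\pm\dot M_g\le D:=M_{|g\eta|}+\dot L^2+R[g\varphi]^2R,\qquad\operatorname{tr}D\le C|Q|.$$
For Hermitian matrices, $\pm H\le H'$ implies $\|H\|_{\rm tr}\le\operatorname{tr}H'$. So (15) and (16) give
$$E|\dot\Psi|\le2a\,E\operatorname{tr}\tilde D+2a^2ET(|\eta|)\le C|Q|.$$
This proves the claim.

By (18), the square roots of $(I_n)_{ii}(\theta)$ and $|Q|^{-1}\operatorname{Var}_\theta T(g)$ differ by at most $C(\int|\eta_\theta-g|^2\varphi_\theta)^{1/2}$. Take $g$ to be a high truncation of $\eta_{\theta_0}$. By dominated convergence, this difference is then as small as we wish near $\theta_0$, uniformly in $n$.

The functions $(I_n)_{ii}$ are therefore equicontinuous, and $\iota$ is continuous. This proves Theorem 3(c). ∎

## 8. Proof of Corollary 4

The nondegeneracy conditions of Theorem 2 can be read off from the intensity $\lambda$ and the K-function.

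Suppose that $a^{\mathsf T}I(\theta)a=0$. For bounded local $f$, Cauchy–Schwarz and Lemma 6 give $n^{-d}E[\bar f(Q_n)\,a\cdot S_{Q_n}]\to0$. Hence $a\cdot\nabla E_\theta f=0$, and so $a\cdot S_A=0$ for every bounded $A$.

In the models considered, $\lambda$ and $\lambda^2K(r)$ are expectations of local functions with bounded second moments. The last identity in (1) extends to such functions by truncation. So both have derivative zero in the direction $a$. It therefore suffices to check that $\theta\mapsto(\lambda,K)$ is injective and has injective differential.

For the Thomas process, the cluster consists of a Poisson number of $N(0,\sigma^2\mathrm{Id})$ points, so Theorem 3(a) applies. The parameters are $(\lambda,\kappa,\sigma)$, and
$$K(r)=|\{x:|x|\le r\}|+\kappa^{-1}P\big(|N(0,2\sigma^2\mathrm{Id})|\le r\big).$$
Both injectivity conditions follow from this formula.

In the other two models, the covariance or kernel $c$ is positive and radial. Its Fourier transform is
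$$s(1+b^2|\omega|^2)^{-\nu-d/2}\qquad\text{or}\qquad se^{-b^2|\omega|^2},$$
with $s<1$ in the determinantal case. In the Cox case, let $a_\theta$ be the inverse Fourier transform of its square root. Differentiating in $\omega$ verifies the decay hypotheses of Theorem 3. The logarithmic derivatives in the parameters have moments of every order against these spectral densities.

In the Cox case, the pair correlation function is $e^c$ and $\lambda=e^{\beta+c(0)/2}$. In the determinantal case, it is $1-c^2/\lambda^2$. So $(\lambda,K)$ determines $c$ and, in the Cox case, $\beta$. The same holds for their differentials. Finally, the displayed spectral densities determine their parameters, and their logarithmic derivatives in those parameters are linearly independent. ∎
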